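\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Var}{\textsf{Var}}
\newcommand{\Res}{\mathcal R}
\newcommand{\Ot}{\widetilde O}
\newcommand{\vol}{\operatorname{vol}}

\title{Multilevel Monte Carlo for the Gaussian volume of a convex body with quadratically many separation queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how many oracle queries are needed to estimate, to relative accuracy $\varepsilon$, the Gaussian measure of a convex set in $\R^n$ that contains the unit ball. The best known bound is of order $n^3\varepsilon^{-2}$. We show that with a separation oracle the complexity is $n^2\varepsilon^{-2}$ up to logarithmic factors, by giving an algorithm and a matching lower bound. The algorithm also finds the Lebesgue volume of an isotropic convex body with $\Ot(n^{5/2}\varepsilon^{-2})$ separation queries. Both upper bounds come from a general result: if $g$ is convex and $G$-Lipschitz, then the Gaussian integral of $e^{-g}$ can be estimated with $\Ot(G^2\varepsilon^{-2})$ first-order queries, and both exponents are optimal. We write the logarithm of this integral as the mean of the optimal value of a random convex problem, and apply multilevel Monte Carlo to stochastic subgradient iterations for that problem. The main step is to separate the fluctuation of the numerical error from its much larger mean.
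\end{abstract}

\section{Introduction}
\label{sec:intro}

The probability that a Gaussian vector lies in a convex set appears in probit likelihoods, in simultaneous confidence statements and in reliability calculations \cite{GB09}. Closely related integrals give the evidence of a Bayesian model with a Gaussian prior and a nonsmooth convex loss. In theoretical computer science, these problems and that of computing the volume of a convex body have served as benchmarks for randomized algorithms since the work of Dyer, Frieze and Kannan \cite{DFK91}.

The fastest known methods combine annealing with a random walk \cite{LV06}. Cousins and Vempala \cite{CV14,CV18} obtained $\Ot(n^3\varepsilon^{-2})$ membership queries for the Gaussian measure of a convex set containing the unit ball, and for the volume of a well-rounded body. Here and below, $\Ot$ hides a fixed power of the logarithm of the problem parameters. Later work has improved rounding \cite{JLLV} and sampling \cite{KV26}. However, we know of no subcubic bound for either problem, even for isotropic bodies, and even when the oracle returns a separating hyperplane. The best lower bound for volume, due to Rademacher and Vempala \cite{RV08}, is $\Omega(n^2/\log n)$ membership queries at constant accuracy. In this paper we close the gap between the exponents $2$ and $3$ for Gaussian volume with a separation oracle, and we go below $3$ for the volume of isotropic bodies.

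Let $\gamma$ be the standard Gaussian measure on $\R^n$ and let $B$ be the closed unit ball. Our basic task is to estimate
\begin{equation}\label{eq:F}
F=-\log\int_{\R^n}e^{-g}\,d\gamma
\end{equation}
to within $\varepsilon\in(0,1]$, where $g$ is convex and $G$-Lipschitz. Up to logarithms, Gaussian volume corresponds to $G=n$. A natural benchmark is the idealized situation in which exact samples from each of the measures $\pi_s\propto e^{-sg}\gamma$, $0\le s\le1$, cost one query. The variance of $g$ under these measures is at most $G^2$, so annealing would cost about $G^2\varepsilon^{-2}$. We reach this cost without being able to produce cheap samples.

Our approach is based on an observation of Anderson, Higham and Sun \cite{AHS}. They showed that for stochastic differential equations with small noise, the $L^2$ distance between two coupled discretizations is dominated by a deterministic error that does not contribute to the variance. Once the variance is analyzed directly, the multilevel method of Giles \cite{Giles08} with a basic Euler scheme matches the cost of exact sampling over a wide range of scalings. We find the same structure in \eqref{eq:F}, with $1/G$ as the small parameter: the errors that we meet have mean of order $G^2$, but only a fluctuation of order $G$ needs to be sampled.

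The following conditions are in force throughout.

\medskip
\noindent\textbf{Running assumption.} \textit{The function $g:\R^n\to\R$ is convex and $G$-Lipschitz, with $G\ge1$. A query at $x$ returns an affine function $\underline g_x$, depending measurably on $x$, such that}
\begin{equation}\label{eq:oracle}
\underline g_x\le g\ \text{ on }\R^n,\qquad |\nabla\underline g_x|\le G,\qquad \underline g_x(x)\ge g(x)-\eta .
\end{equation}
\textit{The tolerance satisfies $\eta\le c\,\varepsilon^2$ for a sufficiently small universal constant $c>0$.}
\medskip

An exact value and subgradient give \eqref{eq:oracle} with $\eta=0$. A \emph{separation oracle} for a closed convex set $K$ either reports that $x\in K$ or returns $a\ne0$ with $a\cdot y\le a\cdot x$ for all $y\in K$. Algorithms use real arithmetic and may draw Gaussian and uniform random variables. The letters $C$ and $c$ denote positive universal constants that may change between occurrences.

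\subsection{Statement of the complexity results}

\begin{theorem}\label{thm:main}
Under the running assumption, there is an algorithm that makes at most
\[
C\,G^2\varepsilon^{-2}\log^3(2nG/\varepsilon)
\]
queries and returns $\widehat F$ with $\E|\widehat F-F|\le\varepsilon/4$. Its arithmetic cost is polynomial in $n$, $G$ and $1/\varepsilon$.
\end{theorem}

\begin{theorem}\label{thm:vol}
Let $K\subset\R^n$ be closed and convex, given by a separation oracle. Each quantity below can be estimated to within $\varepsilon$, with probability at least $3/4$, by an algorithm of polynomial arithmetic cost.
\begin{enumerate}[(i)]
\item If $rB\subset K$ with $0<r\le1$, then $\Ot(n^2r^{-2}\varepsilon^{-2})$ queries suffice for $\log\gamma(K)$.
\item Suppose that $K$ is bounded, that $B\subset K$, and that a uniform point $X\in K$ satisfies $\E|X|^2\le\rho^2$ and $\operatorname{Cov}(X)\preceq\lambda I$ for known $1\le\lambda\le\rho^2$. Then $\Ot(n^2\rho\sqrt\lambda\,\varepsilon^{-2})$ queries suffice for $\log\vol(K)$. For isotropic $K$ this is $\Ot(n^{5/2}\varepsilon^{-2})$.
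\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:lower}
Let $n\ge C$ and $e^{-cn}\le\varepsilon\le1$. Suppose that a randomized algorithm estimates $\log\gamma(K)$ to within $\varepsilon$, with probability at least $3/4$, for every convex body with $B\subset K\subset\sqrt nB$. Then in the worst case it makes at least
\[
\frac{c\,n^2}{\varepsilon^2\log^2(n/\varepsilon)}
\]
separation queries. The same holds for $\log\vol(K)$. Both bounds remain true if each query also returns the exact value and a subgradient of the gauge of $K$.
\end{theorem}

\subsection{The numerical scheme and the main mathematical result}
\label{sec:scheme}

For the purposes of analysis we may assume that $g$ is smooth. Indeed, let $\bar g(x)=\int g(x+\tau y)\,\gamma(dy)$ with $\tau=c\varepsilon^2/(G\sqrt n)$. This function is convex and $G$-Lipschitz, and $0\le\bar g-g\le c\varepsilon^2$. The oracle for $g$ is therefore an oracle for $\bar g$ with tolerance $2c\varepsilon^2$, and $F$ changes by at most $c\varepsilon^2$. All derivatives of $\bar g$ of positive order are bounded, with $\|\nabla^2\bar g\|\le G/\tau$ and $\|\nabla^3\bar g\|\le CG/\tau^2$. From now on we write $g$ for $\bar g$, and fix $\kappa$ such that
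\begin{equation}\label{eq:kappa}
\max\{n+G^2,\ \|\nabla^2g\|_\infty,\ \|\nabla^3g\|_\infty\}\le\kappa\le C(nG/\varepsilon)^4 .
\end{equation}
Only $\log\kappa$ will affect the cost.

Let $\T=\R^2/R\Z^2$ be the two-dimensional torus of side $R\ge8$, and put $A=1-\Delta$ and $\sigma=\sqrt{4\pi}$. For $\R^n$-valued functions on $\T$ we write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the $L^2$ inner product and norm, and we set $\langle u,w\rangle_1=\langle Au,w\rangle$ and $\|w\|_1^2=\|w\|^2+\|\nabla w\|^2$. Let $V$ be the space of $\R^n$-valued trigonometric polynomials with frequencies $k\in(2\pi/R)\Z^2$, $|k|\le N$, where $N\ge1$. Let $\Pi$ be the orthogonal projection onto $V$. Define
\[
q(x)=\frac1{R^2}\sum_{|k|\le N}\frac{e^{ik\cdot x}}{1+|k|^2},\qquad \Gamma=\max\{1,q(0)\}\le C\log(2N).
\]
For $w\in V$, $b\in\R^n$ and $x\in\T$ we have
\begin{equation}\label{eq:kernel}
\langle q(\cdot-x)b,w\rangle_1=b\cdot w(x),\qquad \|q(\cdot-x)b\|_1\le\sqrt\Gamma\,|b|,\qquad |w(x)|\le\sqrt\Gamma\,\|w\|_1 .
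\end{equation}
For $z\in V$ put $X_z=\sigma A^{-1}z$ and
\begin{equation}\label{eq:J}
J_z(w)=\tfrac12\|w\|_1^2+\int_\T g(X_z+w)\,dx,\qquad Y(z)=R^{-2}\min_{w\in V}J_z(w).
\end{equation}
Let $v_z$ be the unique minimizer. We approximate it by the stochastic subgradient method. Starting from $w_0=0$, and with $U_1,U_2,\dots$ independent and uniform on $\T$, set
\begin{equation}\label{eq:sgd}
x_t=X_z(U_t)+w_{t-1}(U_t),\qquad d_t=R^2q(\cdot-U_t)\nabla\underline g_{x_t},\qquad w_t=-\frac{d_1+\dots+d_t}{t}.
\end{equation}
Each step uses one query. We write $w_t(z)$ to display the input.

Now let $z$ and $z'$ be independent standard Gaussian elements of $(V,\langle\cdot,\cdot\rangle)$, and put $\overline Y=\E[Y(z)]$. Let $\alpha$ be independent and uniform on $[0,\pi/2]$, and set
\[
z_\alpha=z\cos\alpha+z'\sin\alpha,\qquad \dot z_\alpha=-z\sin\alpha+z'\cos\alpha .
\]
The levels of our estimator and their limit are
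\begin{equation}\label{eq:levels}
P_\ell=-\frac{\pi\sigma}{2R^2}\,\langle w_{2^\ell}(z_\alpha),\dot z_\alpha\rangle,\qquad
P=-\frac{\pi\sigma}{2R^2}\,\langle v_{z_\alpha},\dot z_\alpha\rangle .
\end{equation}
Successive levels are coupled by using the same run of \eqref{eq:sgd}. We also need one accurate evaluation of $Y(z)$. Run \eqref{eq:sgd} for $T$ steps with input $z$, and let $\bar w=\sum_{t\le T}tw_t/\sum_{t\le T}t$. With $M$ further uniform points $U_i'$, put
\[
y_i=X_z(U_i')+\bar w(U_i'),\qquad
\widehat Y=\frac{\|\bar w\|_1^2}{2R^2}+\frac1M\sum_{i=1}^M\underline g_{y_i}(y_i).
\]

\begin{theorem}\label{thm:var}
Suppose that the running assumption and \eqref{eq:kappa} hold.
\begin{enumerate}[(a)]
\item $|\overline Y-F|\le C\big(\kappa^5e^{-R/40}+G\sqrt n/N+G^2/N^2\big)$.
\item $\E[P\mid z]=\overline Y-Y(z)$ and $\E[P^2]\le\pi^3G^2$. If $2^\ell\eta\le R^2\Gamma G^2$, then
\begin{equation}\label{eq:mainvar}
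\E[(P_\ell-P)^2]\le5\pi^3\,\Gamma G^2\,2^{-\ell}.
\end{equation}
\item If $T\eta\le R^2\Gamma G^2\le T$, then $\E|\widehat Y-Y(z)|\le C\big(R^2\Gamma G^2/T+G\sqrt{\Gamma/M}\big)+\eta$.
\end{enumerate}
\end{theorem}

Part (a) is a finite-volume form of the dimensional reduction of Parisi and Sourlas \cite{PS79}. The underlying identity on $\R^2$ was proved for convex potentials by Albeverio, De Vecchi and Gubinelli \cite[Theorem~3]{ADG20}, using supersymmetry and building on \cite{KLP84}. We need an error bound on the torus, and we derive one by Gaussian integration by parts. The rotation in \eqref{eq:levels} comes from the Maurey--Pisier proof of Gaussian concentration \cite{Pisier86}. Multilevel estimators over the length of a subgradient run were used in \cite{ACJJS21} to estimate minimizers.

It is worth comparing \eqref{eq:mainvar} with an $L^2$ analysis. Ignore logarithms for the moment. After $2^\ell$ steps the error in the optimal value is of order $G^22^{-\ell}$. Levels built from approximate optimal values would thus have mean square difference of order $G^42^{-2\ell}$, and the multilevel cost would be $G^4\varepsilon^{-2}$. As in \cite{AHS}, this bound counts a systematic error as if it were noise. The fluctuation of $Y$ is governed by its gradient, which is a multiple of $v_z$, and the squared error in $v_z$ is only $G^22^{-\ell}$. Subgradient iterates need not depend continuously on $z$, so we cannot simply apply the Poincar\'e inequality to them. Instead, $\widehat Y$ pays for the systematic part once, and the levels \eqref{eq:levels} carry only the fluctuation.

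\section{Complexity analysis}

\subsection{Annealing with standard Monte Carlo}
\label{sec:standard}

We first recall the cost of the usual approach. Differentiating $-\log\int e^{-sg}d\gamma$ in $s$ gives
\begin{equation}\label{eq:TI}
F=\int_0^1\pi_s(g)\,ds,\qquad\text{where }\pi_s(g)=\int g\,d\pi_s .
\end{equation}
Annealing along this path uses about $G^2\varepsilon^{-2}$ samples, while annealing in the variance of the Gaussian uses $\Ot(n\varepsilon^{-2})$. The sampler of Gopi, Lee and Liu \cite{GoLL22} costs $\Ot(G^2)$ queries per sample. The total is $\Ot(G^2\min\{G^2,n\}\varepsilon^{-2})$. For $G=n$ this is the cubic bound, which arises as the product of $n$ samples and $n^2$ queries per sample.

\subsection{Subgradient-based multilevel Monte Carlo}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $C_1$ be a large universal constant, and choose
\begin{gather*}
R=C_1\log(2nG/\varepsilon),\qquad N=C_1G\sqrt n/\varepsilon,\qquad L=\lceil\log_2(C_1\Gamma G^2\varepsilon^{-2})\rceil,\\
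T=\lceil C_1R^2\Gamma G^2/\varepsilon\rceil,\qquad M=\lceil C_1\Gamma G^2\varepsilon^{-2}\rceil,\qquad M_\ell=\lceil C_1(L+1)\Gamma G^2\varepsilon^{-2}2^{-\ell}\rceil .
\end{gather*}
The conditions on $\eta$ in Theorem \ref{thm:var} hold for $T$ and for all $\ell\le L$, provided the constant in the running assumption is small enough.

Draw $z$ once. With $P_{-1}=0$, our estimator is
\[
\widehat F=\widehat Y+\widehat Q,\qquad \widehat Q=\sum_{\ell=0}^L\frac1{M_\ell}\sum_{i=1}^{M_\ell}(P_\ell-P_{\ell-1})^{[i]} .
\]
All the samples share $z$, and each has its own $z'$, $\alpha$ and $(U_t)$. They are therefore conditionally independent given $z$, and $\E[\widehat Q\mid z]=\E[P_L\mid z]$. By Theorem \ref{thm:var}(b), $\E[(P_\ell-P_{\ell-1})^2]\le C\Gamma G^22^{-\ell}$ for $0\le\ell\le L$. Hence
\begin{align*}
\E\big[(\widehat Q-\overline Y+Y(z))^2\big]
&=\E\big[\Var(\widehat Q\mid z)\big]+\E\big[\E[P_L-P\mid z]^2\big]\\
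&\le\sum_{\ell=0}^L\frac{C\Gamma G^22^{-\ell}}{M_\ell}+C\Gamma G^22^{-L}\le\frac{C\varepsilon^2}{C_1}.
\end{align*}
Now write
\[
\widehat F-F=\big(\widehat Y-Y(z)\big)+\big(\widehat Q-\overline Y+Y(z)\big)+\big(\overline Y-F\big).
\]
Parts (c) and (a) of Theorem \ref{thm:var}, with \eqref{eq:kappa}, control the first and last terms. For large $C_1$ and small $c$ we obtain $\E|\widehat F-F|\le\varepsilon/4$, including the error from smoothing $g$. The number of queries is
\[
T+M+\sum_{\ell=0}^LM_\ell2^\ell\le C\,(R^2+L^2)\,\Gamma G^2\varepsilon^{-2},
\]
and each of $R$, $L$ and $\Gamma$ is $O(\log(2nG/\varepsilon))$. All computations take place in $V$, which has dimension $O(nN^2R^2)$.
\end{proof}

\subsection{Convex sets}
\label{sec:sets}

We deduce Theorem \ref{thm:vol} by two Richardson extrapolations, using Lemma \ref{lem:extrap} in the appendix. Whenever several estimates must be accurate at once, we take for each the median of logarithmically many independent runs.

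\begin{proof}[Proof of Theorem \ref{thm:vol}(i)]
Let $p(x)=\inf\{s>0:x\in sK\}$ be the gauge of $K$, which is convex and $(1/r)$-Lipschitz. For $0<y\le1/2$ set
\[
g_y=\frac ny(p-1)_+,\qquad W(y)=\int e^{-g_y}d\gamma,\qquad W(0)=\gamma(K).
\]

\emph{The oracle.} We first implement \eqref{eq:oracle} for $g_y$, with $G=n/(yr)$. If $x\in K$, return the zero function. Otherwise, bisection on $[1,|x|/r]$ finds $s$ with $x/s\notin K$ and $s\ge p(x)-\eta y/n$. Let $a$ be the separating vector at $x/s$. Since $rB\subset K$, we can scale it so that $a\cdot x/s=1$, and then $|a|\le1/r$ and $a\cdot x'\le p(x')$ for all $x'$. The function $x'\mapsto(n/y)(a\cdot x'-1)$ satisfies \eqref{eq:oracle}. This takes $O(\log(2+G|x|/\eta))$ separation queries.

In the algorithm of Theorem \ref{thm:main}, the Gaussian part of each query point has second moment at most $Cn$, and the remaining part has norm at most $R^2\Gamma G$. The expected overhead is therefore logarithmic. Stopping the whole computation when it exceeds twenty times our bound on its expected cost adds at most $1/20$ to the failure probability.

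\emph{Removing the penalty.} Let $\psi(u)=\gamma((1+u)K)$ and let $E$ be a standard exponential variable. Since $e^{-g_y(x)}=\Prob(p(x)\le1+yE/n)$, we have $W(y)=\E[\psi(yE/n)]$. Also
\[
\psi(u)=(2\pi)^{-n/2}(1+u)^n\int_Ke^{-(1+u)^2|x|^2/2}dx ,
\]
so $\psi(u)\le e^{nu}\gamma(K)$ for $u\ge0$. In particular $\gamma(K)\le W(y)\le2\gamma(K)$.

The last display defines an analytic function near $[0,\infty)$. Let $u\ge0$, let $\zeta$ be complex with $|\zeta-u|\le1/(4n)$, and put $\beta^2=1-3/(4n)$. Then $|1+\zeta|^n\le e^{1/4}(1+u)^n$ and $\operatorname{Re}\,(1+\zeta)^2\ge\beta^2(1+u)^2$. It follows that
\[
|\psi(\zeta)|\le e^{1/4}\beta^{-n}\gamma(\beta(1+u)K)\le3\psi(u).
\]
Cauchy's estimate gives $|\psi^{(k)}(u)|\le3\,k!\,(4n)^ke^{nu}\gamma(K)$, and so
\[
|W^{(k)}(y)|\le3\,k!\,4^k\,\E[E^ke^{E/2}]\,\gamma(K)=6\cdot8^k(k!)^2\gamma(K),\qquad 0\le y\le1/2 .
\]
Take $k=\lceil\log_2(100/\varepsilon)\rceil$ and $h=1/(16k^3)$. By Lemma \ref{lem:extrap},
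\[
\Big|\gamma(K)-\sum_{j=1}^kc_jW(j^2h)\Big|\le6(8k^3h)^k\gamma(K)\le0.06\,\varepsilon\,\gamma(K),\qquad |c_j|\le2 .
\]
Use Theorem \ref{thm:main} to estimate each $\log W(j^2h)$ to within $\varepsilon/(100k)$. This adds an error of at most $0.08\,\varepsilon\,\gamma(K)$, so the logarithm of the result is within $\varepsilon$ of $\log\gamma(K)$. Every call has $G\le16k^3n/r$, which proves the query bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vol}(ii)]
Put $\Psi(t)=\log\int_Ke^{-t|x|^2/2}dx$. We want $\Psi(0)$. For $0<t\le1$,
\[
\Psi(t)=\tfrac n2\log(2\pi/t)+\log\gamma(\sqrt tK),
\]
which part (i) estimates with $r=\sqrt t$.

By Klartag's theorem \cite{Klartag23}, the uniform measure on $K$ has Poincar\'e constant $C_P\le C\lambda\log(2n)$. By the Gromov--Milman inequality \cite{GM83}, the variable $D=|X|-\E|X|$ then satisfies $\E\exp(c|D|/\sqrt{C_P})\le2$. Let
\[
S=\tfrac12\big(|X|^2-(\E|X|)^2\big)=D\,\E|X|+\tfrac12D^2,\qquad s=\rho\sqrt\lambda\log(2n).
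\]
Then $\|S\|_{L^{2k}}\le Ck^2s$ for all $k\ge1$. For $0\le t\le c/s$ we also have
\[
\E e^{-2tS}\le\E e^{2t\rho|D|}\le2,\qquad \E e^{-tS}\ge e^{-t\E S}\ge1/2 .
\]
By Cauchy--Schwarz, the $k$th absolute moment of $S$ under the law tilted by $e^{-tS}$ is at most $(Ck^2s)^k$. For $k\ge2$, the derivative $\Psi^{(k)}(t)$ is, up to sign, the $k$th cumulant of $S$ under that law. The moment--cumulant formula and H\"older's inequality bound a $k$th cumulant by $k^{2k}$ times the $k$th absolute moment. Thus $|\Psi^{(k)}(t)|\le(Ck^4s)^k$ on $[0,c/s]$.

Take $k=\lceil\log_2(4/\varepsilon)\rceil$ and $h=c/(k^5s)$. Lemma \ref{lem:extrap} gives $|\Psi(0)-\sum_jc_j\Psi(j^2h)|\le2^{-k}\le\varepsilon/4$. Estimating each $\Psi(j^2h)$ to within $\varepsilon/(4k)$ costs $\Ot(n^2h^{-1}\varepsilon^{-2})$ queries, as required. An isotropic body contains $B$ and has $\rho=\sqrt n$ and $\lambda=1$.
\end{proof}

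\subsection{Comparisons}

The table collects the query bounds, with logarithmic factors omitted.

\begin{center}
\begin{tabular}{|l|c|c|c|}
\hline
Problem & Annealing & This paper & Optimal?\\ \hline
$G$-Lipschitz potential & $G^2\min\{G^2,n\}\varepsilon^{-2}$ & $G^2\varepsilon^{-2}$ & yes\\ \hline
Gaussian volume, $B\subset K$ & $n^3\varepsilon^{-2}$ & $n^2\varepsilon^{-2}$ & yes\\ \hline
Volume, $K$ isotropic & $n^3\varepsilon^{-2}$ & $n^{5/2}\varepsilon^{-2}$ & not known\\ \hline
\end{tabular}
\end{center}

Optimality in the first row follows from Theorem \ref{thm:lower} and the reduction in section \ref{sec:sets}. An algorithm for \eqref{eq:F} using $\Ot(G^a\varepsilon^{-b})$ exact first-order queries would find Gaussian volumes with $\Ot(n^a\varepsilon^{-b})$ gauge queries. This forces $a\ge2$ and $b\ge2$.

The annealing bounds need only values or membership queries, whereas our upper bounds need subgradients or separation. Simulating a separation query costs $\Ot(n)$ membership queries \cite{LSV18}, so we do not improve the upper bounds in the membership model. Theorem \ref{thm:lower} does apply in that model, where it adds the factor $\varepsilon^{-2}$ to the bound of \cite{RV08}, at the price of a logarithm.

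Multilevel Monte Carlo was first brought to bear on the query complexity of normalizing constants by Ge, Lee and Lu \cite{GLL20}. For smooth strongly convex potentials of bounded condition number they obtained $\Ot(n^{4/3}\varepsilon^{-2})$ queries, bounding the variance of each level by the $L^2$ distance between Langevin paths. They also proved a lower bound of $n^{1-o(1)}\varepsilon^{-2+o(1)}$. Samplers with subpolynomial dependence on the dimension have since been found \cite{OpenAI26,Guo26}. Those algorithms require a Lipschitz gradient, and their cost is at least linear in the condition number or assumes that it is bounded. Our bound involves the smoothness only through the logarithm of \eqref{eq:kappa}.

\section{Proof of Theorem \ref{thm:var}}
\label{sec:proof}

The proof rests on five lemmas. The first two concern the finite-dimensional problem \eqref{eq:J}. Write $\phi_z=X_z+v_z$.

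\begin{lemma}\label{lem:envelope}
The function $Y$ is continuously differentiable, and for $z,z'\in V$ and $x\in\T$,
\[
\nabla Y(z)=-\sigma R^{-2}v_z,\qquad \|v_z\|_1\le GR,\qquad |\phi_z(x)-\phi_{z'}(x)|\le\sigma\sqrt\Gamma\,\|z-z'\| .
\]
Here the gradient is taken with respect to $\langle\cdot,\cdot\rangle$.
\end{lemma}

\begin{proof}
The minimizer satisfies $Av_z+\Pi\nabla g(\phi_z)=0$. Pairing with $v_z$ gives $\|v_z\|_1^2\le GR\|v_z\|$, which is the second claim. The same equation reads $A\phi_z+\Pi\nabla g(\phi_z)=\sigma z$. Subtract the equation for $z'$, pair with $\phi_z-\phi_{z'}$, and use the monotonicity of $\nabla g$. This yields $\|\phi_z-\phi_{z'}\|_1\le\sigma\|z-z'\|$, and the third claim follows from \eqref{eq:kernel}. Finally, $v_z$ is unique and continuous in $z$, so the envelope theorem gives $R^2\nabla Y(z)=\sigma A^{-1}\Pi\nabla g(\phi_z)=-\sigma v_z$.
\end{proof}

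The next lemma is the usual analysis of the strongly convex subgradient method, as in \cite{LSB12}, adapted to \eqref{eq:oracle}.

\begin{lemma}\label{lem:sgd}
Fix $z\in V$ and let $S=R^2\sqrt\Gamma\,G$. If $T\eta\le R^2\Gamma G^2$, then
\[
\E\|w_T-v_z\|_1^2\le\frac{5S^2}T,\qquad \E[J_z(\bar w)-J_z(v_z)]\le\frac{10S^2}T .
\]
\end{lemma}

\begin{proof}
Write $v=v_z$, $\Phi(w)=\int_\T g(X_z+w)\,dx$ and
\[
D(w)=\Phi(w)-\Phi(v)+\langle v,w-v\rangle_1 .
\]
The gradient of $\Phi$ at $v$ with respect to $\langle\cdot,\cdot\rangle_1$ is $-v$. Hence $D\ge0$, and $J_z(w)-J_z(v)=\frac12\|w-v\|_1^2+D(w)$. By \eqref{eq:kernel} and \eqref{eq:oracle},
\[
\langle d_t,w_{t-1}-v\rangle_1\ge R^2\big[g(x_t)-g(\phi_z(U_t))-\eta\big].
\]
Averaging over $U_t$ gives
\[
\E\langle d_t+v,w_{t-1}-v\rangle_1\ge\E D(w_{t-1})-\eta R^2 .
\]
Moreover, $\|d_t+v\|_1\le2S$ and $t(w_t-v)=(t-1)(w_{t-1}-v)-(d_t+v)$. Squaring this identity, taking expectations and summing, we obtain
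\[
t^2\,\E\|w_t-v\|_1^2+2\sum_{s=1}^{t-1}s\,\E D(w_s)\le4S^2t+\eta R^2t(t-1)\le5S^2t,\qquad 1\le t\le T+1 .
\]
The first claim follows. We also find that
\[
\sum_{s=1}^Ts\,\E[J_z(w_s)-J_z(v)]\le\tfrac52S^2T+\tfrac52S^2(T+1).
\]
Dividing by $T(T+1)/2$ and using the convexity of $J_z$ gives the second claim.
\end{proof}

We now remove the frequency cutoff. Let $\xi$ be an $\R^n$-valued white noise on $\T$. Then $X=\sigma A^{-1}\xi$ is a continuous stationary Gaussian field. For $s\in[0,1]$ define
\[
\mathcal E_s=R^{-2}\min_{w\in H^1}\Big\{\tfrac12\|w\|_1^2+s\int_\T g(X+w)\,dx\Big\}.
\]
Fix $s$ for the moment. Let $v$ be the unique minimizer, and put $\phi=X+v$ and $f(y)=|y|^2/2+sg(y)$. Then $Av=-s\nabla g(\phi)$, so $v\in H^2$, $\|v\|_1\le GR$, and
\begin{equation}\label{eq:spde}
-\Delta\phi+\nabla f(\phi)=\sigma\xi .
\end{equation}
By uniqueness, translating $\xi$ translates $\phi$. In particular, $v$ and $\phi$ are stationary. The Fourier series of $X$ gives $\E|X(x)-X(0)|^2\le Cn|x|$, and stationarity gives $\E|v(x)-v(0)|^2\le|x|^2R^{-2}\E\|\nabla v\|^2\le G^2|x|^2$. Therefore
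\begin{equation}\label{eq:holder}
\E|\phi(x)-\phi(0)|^2\le C\kappa|x|,\qquad |x|\le1 .
\end{equation}

Let $H(x)=s\nabla^2g(\phi(x))$ and $\Res=(A+H)^{-1}$. The properties of this operator that we use are listed in Lemma \ref{lem:res} in the appendix. If $\xi$ is shifted by $b\in L^2$, then $\phi$ changes by $\sigma(A+H_b)^{-1}b$, where $H_b$ is the average of $s\nabla^2g$ along the segment between the two solutions. By Lemma \ref{lem:res}, this change is at most $C\kappa\|b\|$ uniformly on $\T$. It follows that $H_b\to H$ uniformly as $\|b\|\to0$, so the directional derivative of $\phi$ along $b$ is $\sigma\Res b$.

A square-integrable functional that is Lipschitz under such shifts belongs to the Malliavin space $\mathbb D^{1,2}$, and its Malliavin derivative $\mathcal D$ is given by its directional derivatives \cite[Section~5.11]{Bogachev98}. Fix a unit vector $a\in\R^n$. For a smooth scalar function $\beta$ on $\T$, the variable $B_\beta=\langle\beta a,\phi\rangle$ thus has
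\[
\mathcal DB_\beta=\sigma\Res(\beta a).
\]
The following identity plays the part of supersymmetry.

\begin{lemma}\label{lem:ward}
For $U\in\mathbb D^{1,2}$ and $j=1,2$,
\[
\E[UB_{\partial_j\beta}]=\E\langle\mathcal DU,\partial_j\mathcal DB_\beta\rangle .
\]
\end{lemma}

\begin{proof}
Since $\|\Res(\beta a)\|_1\le\|\beta\|$, both sides are continuous in $U\in\mathbb D^{1,2}$. We may therefore assume that $U=u(y)$. Here $y$ is the standard Gaussian vector of real Fourier coefficients of $\xi$ with frequencies in some ball, and $u$ is smooth and bounded with bounded derivatives.

Let $\Omega$ be the antisymmetric matrix that represents $\partial_j$ on these modes. The translation $\xi\mapsto\xi(\cdot+te_j)$ preserves the law of $\xi$ and maps $y$ to $e^{t\Omega}y$. Hence
\[
\E[UB_{\beta(\cdot+te_j)}]=\E[u(e^{t\Omega}y)B_\beta].
\]
Differentiate at $t=0$ and integrate by parts in $y$. This gives
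\[
\E[UB_{\partial_j\beta}]=\E[(\nabla u\cdot\Omega y)B_\beta]=\E[\operatorname{tr}(\Omega\nabla^2u)B_\beta]+\E\langle\mathcal DU,\partial_j\mathcal DB_\beta\rangle .
\]
The trace vanishes because $\Omega$ is antisymmetric.
\end{proof}

\begin{lemma}\label{lem:stein}
If $\theta\in C^1(\R^n)$ is bounded with bounded gradient, then
\[
\big|\E\big[(\theta\,\partial_af-\partial_a\theta)(\phi(0))\big]\big|\le C\kappa^2\big(\|\theta\|_\infty+\|\nabla\theta\|_\infty\big)e^{-R/40}.
\]
\end{lemma}

\begin{proof}
Use coordinates $x\in[-R/2,R/2)^2$ on $\T$, and put $\delta=e^{-R/20}$. Fix a smooth nonincreasing function $\omega$ on $[0,\infty)$ with $\omega(0)=1$ and $\omega=0$ on $[1,\infty)$. Define
\[
\zeta(x)=\omega(|x|^2/\delta^2),\qquad \varrho(x)=-\frac{\omega'(|x|^2/\delta^2)}{\pi\delta^2}.
\]
Then $\varrho$ is a probability density supported in $\{|x|\le\delta\}$, with $\|\nabla\varrho\|\le C\delta^{-2}$, and $\|\zeta\|\le C\delta$. Since $\nabla\zeta=-2\pi x\varrho$,
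\begin{equation}\label{eq:bump}
2\pi(2\varrho+x\cdot\nabla\varrho)=-\Delta\zeta .
\end{equation}

Let $U=\theta(\phi(0))$ and $p=\nabla\theta(\phi(0))$, so that $\langle\mathcal DU,b\rangle=\sigma\,p\cdot(\Res b)(0)$. Testing \eqref{eq:spde} against $\varrho a$ gives
\[
\int_\T\varrho\,\partial_af(\phi)\,dx=\sigma\xi(\varrho a)+B_{\Delta\varrho}.
\]
Multiply by $U$ and take expectations. Apply Gaussian integration by parts to the first term, and Lemma \ref{lem:ward} with $\beta=\partial_j\varrho$ to the second. With $u_j=\Res(\partial_j\varrho\,a)$, the result is
\begin{equation}\label{eq:afteribp}
\E\Big[U\int_\T\varrho\,\partial_af(\phi)\,dx\Big]=\sigma^2\,\E\Big[p\cdot\Res\big(\varrho a+\partial_1u_1+\partial_2u_2\big)(0)\Big].
\end{equation}

We evaluate the last two terms by a commutator. Let $\chi_j$ be a smooth periodic function of $x_j$ that equals $x_j$ for $|x_j|\le R/4$ and has $|\chi_j'|+|\chi_j''|\le C$. Expanding $(A+H)(\chi_ju_j)$ shows that
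\[
2\partial_ju_j=x_j\partial_j\varrho\,a-(A+H)(\chi_ju_j)+r_j,\qquad r_j=2(1-\chi_j')\partial_ju_j-\chi_j''u_j .
\]
The middle term makes no contribution to \eqref{eq:afteribp}, because $\chi_j(0)=0$. The remainder $r_j$ is supported in $\{|x|\ge R/4\}$. The weighted estimate of Lemma \ref{lem:res} therefore gives $\|r_j\|\le Ce^{-R/8}\delta^{-2}=Ce^{-R/40}$, and so $|(\Res r_j)(0)|\le C\kappa e^{-R/40}$.

Since $\sigma^2/2=2\pi$, identity \eqref{eq:bump} now shows that the right side of \eqref{eq:afteribp} equals $\E[p\cdot\Res(-\Delta\zeta\,a)(0)]$, up to an error of at most $C\kappa\|\nabla\theta\|_\infty e^{-R/40}$. Furthermore,
\[
\Res(-\Delta\zeta\,a)(0)=a-\Res\big((I+H)\zeta a\big)(0),
\]
and the last term has norm at most $C\kappa^2\delta$. The main term is thus $\E[p\cdot a]=\E[\partial_a\theta(\phi(0))]$.

Finally, $\nabla f$ is $2\kappa$-Lipschitz. By \eqref{eq:holder}, the left side of \eqref{eq:afteribp} differs from $\E[U\partial_af(\phi(0))]$ by at most $C\|\theta\|_\infty\kappa^{3/2}\delta^{1/2}$. As $\delta^{1/2}=e^{-R/40}$, the lemma follows.
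\end{proof}

\begin{lemma}\label{lem:energy}
$|\E[\mathcal E_1]-F|\le C\kappa^5e^{-R/40}$.
\end{lemma}

\begin{proof}
Write $\phi_s$ to show the dependence on $s$. Lemma \ref{lem:poisson} in the appendix provides $u$ with
\[
g-\pi_s(g)=\nabla f\cdot\nabla u-\Delta u,\qquad |\nabla u|+\|\nabla^2u\|\le C\kappa^2 .
\]
Apply Lemma \ref{lem:stein} with $\theta=\partial_iu$ and $a=e_i$, and sum over the $n\le\kappa$ coordinates. This gives
\[
|\E[g(\phi_s(0))]-\pi_s(g)|\le C\kappa^5e^{-R/40}.
\]
For each realization of $X$, the map $s\mapsto\mathcal E_s$ is continuous and concave, vanishes at $0$, and has supergradient $R^{-2}\int_\T g(\phi_s)\,dx$. Integrating in $s$ and using stationarity, we get $\E[\mathcal E_1]=\int_0^1\E[g(\phi_s(0))]\,ds$. Now compare with \eqref{eq:TI}.
\end{proof}

It remains to assemble these estimates.

\begin{proof}[Proof of Theorem \ref{thm:var}]
(a) Take $z=\Pi\xi$, so that $X_z=\Pi X$. We have
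\[
\E|X(0)-\Pi X(0)|^2=\frac{\sigma^2n}{R^2}\sum_{|k|>N}(1+|k|^2)^{-2}\le CnN^{-2}.
\]
Replacing $X$ by $\Pi X$ in the definition of $\mathcal E_1$ therefore changes its mean by at most $CG\sqrt n/N$. Next, let $w\in H^1$ and $w'=w-\Pi w$. Then
\[
J_z(\Pi w)-J_z(w)\le GR\|w'\|-\tfrac12\|w'\|_1^2\le GR\|w'\|-\tfrac12N^2\|w'\|^2\le\frac{G^2R^2}{2N^2}.
\]
Restricting the minimum to $V$ thus changes its normalized value by at most $G^2/(2N^2)$. The claim follows from Lemma \ref{lem:energy}.

(b) By Lemma \ref{lem:envelope},
\[
Y(z')-Y(z)=-\frac\sigma{R^2}\int_0^{\pi/2}\langle v_{z_t},\dot z_t\rangle\,dt=\E[P\mid z,z'] .
\]
Averaging over $z'$ gives $\E[P\mid z]=\overline Y-Y(z)$.

For each value of $\alpha$, the variables $z_\alpha$ and $\dot z_\alpha$ are independent standard Gaussians on $V$. The error $w_{2^\ell}(z_\alpha)-v_{z_\alpha}$ is a function of $z_\alpha$ and $(U_t)$ alone. We may therefore integrate over $\dot z_\alpha$ first. Using $\pi^2\sigma^2/4=\pi^3$ and Lemma \ref{lem:sgd}, we obtain
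\[
\E[(P_\ell-P)^2]=\frac{\pi^3}{R^4}\,\E\|w_{2^\ell}(z_\alpha)-v_{z_\alpha}\|^2\le5\pi^3\Gamma G^22^{-\ell}.
\]
In the same way, $\E[P^2]=\pi^3R^{-4}\E\|v_z\|^2\le\pi^3G^2$.

(c) Lemma \ref{lem:sgd} gives
\[
\E\big|R^{-2}J_z(\bar w)-Y(z)\big|\le10R^2\Gamma G^2/T\le10 .
\]
By strong convexity, $R^{-2}\E\|\bar w-v_z\|^2\le20$. Replacing $\underline g_{y_i}(y_i)$ by $g(y_i)$ changes $\widehat Y$ by at most $\eta$. After this replacement, and given $z$ and $\bar w$, the estimator $\widehat Y$ has mean $R^{-2}J_z(\bar w)$ and variance $M^{-1}\Var(g(y_1)\mid z,\bar w)$.

Translations act orthogonally on $V$, so the law of $\phi_z(x)$ does not depend on $x$. Let $\mu=\E[g(\phi_z(0))]$. Then
\begin{align*}
\E\big[\Var(g(y_1)\mid z,\bar w)\big]&\le\E[(g(y_1)-\mu)^2]\\
&\le2\Var\big(g(\phi_z(0))\big)+2G^2R^{-2}\E\|\bar w-v_z\|^2 .
\end{align*}
By Lemma \ref{lem:envelope} and the Gaussian Poincar\'e inequality, $\Var(g(\phi_z(0)))\le\sigma^2\Gamma G^2$. The right side is therefore at most $C\Gamma G^2$, and the result follows.
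\end{proof}

\section{Sharpness: an example with random facets}
\label{sec:lower}

We now prove Theorem \ref{thm:lower}. The bodies are balls cut by many random half-spaces, a construction that goes back to Nazarov \cite{Nazarov03}. Changing the density of the cuts by a factor $1+\delta$ changes the logarithm of the volume by nearly $n\delta$. A query, on the other hand, reveals only one cut and yields information of order $\delta^2$.

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Let $\varphi$ and $\overline\Phi$ be the standard normal density and upper tail function. Set
\[
t^2=24\log(n/\varepsilon),\qquad m=\frac n{16t^2},\qquad \Lambda=\frac m{\overline\Phi(t)},\qquad \delta=\frac{10\varepsilon}m,\qquad r_0=\frac{\sqrt n}2 .
\]
For large $n$ and small $c$ we have $t\ge4$, $m\ge10$ and $\delta\le1$. The bound $\overline\Phi(t)\ge t\varphi(t)/(1+t^2)$ gives $\Lambda\le Cne^{t^2/2}$. For $\beta\in[1,2]$ let $\mathcal P$ be a Poisson process on $\R^n$ with intensity $\beta\Lambda\gamma$, and put
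\[
K=\{x:\ |x|\le r_0,\ a\cdot x\le tr_0\text{ for all }a\in\mathcal P\}.
\]
We have $B\subset K$ unless some $a\in\mathcal P$ has $|a|>2\sqrt n$. That event has probability at most $2\Lambda e^{-n/2}\le0.01$.

Let $W=\int_K\nu(x)\,dx$, where $\nu$ is either $1$ or the standard Gaussian density. If $|x|=ur_0$ with $0<u\le1$, then $\Prob(x\in K)=e^{-\beta\mu(u)}$, where $\mu(u)=\Lambda\overline\Phi(t/u)\le m$. Let $Q_\beta$ be the probability measure on $r_0B$ with density proportional to $\nu(x)\Prob(x\in K)$. It is rotation invariant.

\medskip
\noindent\textbf{The mean of $W$.}
The derivative $\mu'(u)=\Lambda tu^{-2}\varphi(t/u)$ is increasing on $(0,1]$. Hence $\mu'\le(1+t^2)m\le n/8$. Under $Q_\beta$, the density of $u$ has logarithmic derivative at least
\[
(n-1)-r_0^2-\beta n/8\ge n/4 .
\]
So $1-u$ is stochastically smaller than an exponential variable with mean $4/n$. It follows that
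\[
-\frac d{d\beta}\log\E[W]=\E_{Q_\beta}[\mu(u)]\ge m-\frac n8\cdot\frac4n\ge\frac m2 .
\]
The values of $\log\E[W]$ at $\beta=1$ and $\beta=1+\delta$ therefore differ by at least $5\varepsilon$.

\medskip
\noindent\textbf{The variance of $W$.}
The formula for Poisson void probabilities gives
\[
\frac{\E[W^2]}{(\E[W])^2}=\iint\exp\Big(\beta\Lambda\,\gamma\{a:\ a\cdot x>tr_0,\ a\cdot x'>tr_0\}\Big)\,Q_\beta(dx)\,Q_\beta(dx').
\]
Let $\theta$ and $\theta'$ be the directions of $x$ and $x'$, which are independent and uniform on the sphere.

Suppose first that $\theta\cdot\theta'\le1/2$. Then $|\theta+\theta'|^2\le3$, and the set in braces is contained in $\{a\cdot(\theta+\theta')>2t\}$. The exponent is then at most
\[
2\Lambda e^{-2t^2/3}\le Cne^{-t^2/6}=C\varepsilon^4n^{-3}.
\]
The event $\theta\cdot\theta'>1/2$ has probability at most $e^{-n/8}$, and on it the exponent is at most $2m\le n/16$. Thus
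\[
\frac{\Var(W)}{(\E[W])^2}\le C\varepsilon^4n^{-3}+e^{-n/16}\le\frac{\varepsilon^2}{400}.
\]
By Chebyshev's inequality, $|\log W-\log\E[W]|\le\varepsilon$ with probability at least $0.99$.

\medskip
\noindent\textbf{The information in a query.}
We answer a query at $x\ne0$ by revealing a point of $\mathcal P$ that maximizes $a\cdot x$, with a fixed rule for ties, or by reporting that $\mathcal P$ is empty. This determines the gauge of $K$ at $x$, a subgradient, and a valid answer to the separation query.

Fix the random seed of the algorithm. By induction, the earlier answers determine $\mathcal P$ on a finite union $\mathcal H$ of half-spaces. Conditionally on these answers, $\mathcal P$ is still a Poisson process with intensity $\beta\Lambda\gamma$ outside $\mathcal H$. At the next query, let $y$ be the largest value of $a\cdot x$ among the known points, with $y=-\infty$ if there are none. The answer is found by scanning the set $\{a\notin\mathcal H:\ a\cdot x>y\}$, in decreasing order of $a\cdot x$, until the first point of $\mathcal P$ is met.

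Let $b$ be the $\Lambda\gamma$-measure of this set. The $\Lambda\gamma$-measure scanned before stopping is an exponential variable with rate $\beta$, censored at $b$. Given this variable, the position of the point has a law that does not depend on $\beta$. The conditional relative entropy of the answer under $\beta=1$, with respect to $\beta=1+\delta$, is therefore
\[
\big(\delta-\log(1+\delta)\big)(1-e^{-b})\le\delta^2/2 .
\]
By the chain rule, the transcripts of $Q$ queries have relative entropy at most $Q\delta^2/2$.

\medskip
Suppose now that the algorithm makes at most $Q$ queries on admissible bodies, and stop it after $Q$ queries on any other body. Compare its output with the midpoint of the two values of $\log\E[W]$. This identifies $\beta\in\{1,1+\delta\}$ with probability at least $3/4-0.02$ under either hypothesis. The two transcript laws are thus at total variation distance at least $0.46$. Pinsker's inequality gives $Q\delta^2/2\ge2(0.46)^2$. Hence $Q\ge cm^2\varepsilon^{-2}$, which is the stated bound.
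\end{proof}

\section{Summary}

We have shown that, up to logarithmic factors, the Gaussian measure of a convex set containing the unit ball has separation query complexity $n^2\varepsilon^{-2}$. For a $G$-Lipschitz convex perturbation of a Gaussian, the normalizing constant has first-order query complexity $G^2\varepsilon^{-2}$. The upper bounds use only the basic subgradient method. The saving comes from sampling the fluctuation of a random optimal value on many levels, while computing the value itself just once.

Two questions are left open.
\begin{enumerate}[(i)]
\item For the Lebesgue volume of an isotropic body we obtain the exponent $5/2$ and not $2$. The loss arises because our extrapolation needs a Gaussian of variance about $\sqrt n$. Can it be avoided?
\item With a membership oracle, the exponent for Gaussian volume is still only known to lie between $2$ and $3$. Is separation strictly more powerful for this problem?
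\end{enumerate}

\appendix
\section{Auxiliary lemmas}

\begin{lemma}\label{lem:res}
Let $H$ be a measurable field of symmetric matrices on $\T$ with $0\preceq H\preceq\kappa I$, where $\kappa\ge1$. Then $\Res=(A+H)^{-1}$ is self-adjoint on $L^2$. For $b\in L^2$ and $u=\Res b$,
\[
\|u\|_1\le\|b\|,\qquad \sup_\T|u|\le C\|Au\|\le C\kappa\|b\|,\qquad
\int_\T e^{|x|}\big(|u|^2+|\nabla u|^2\big)\le4\int_\T e^{|x|}|b|^2 ,
\]
where $|x|$ is the distance to $0$ in $\T$.
\end{lemma}

\begin{proof}
Existence, symmetry and the first bound follow from the Lax--Milgram theorem. Then $\|Au\|=\|b-Hu\|\le2\kappa\|b\|$. The supremum bound follows from Cauchy--Schwarz in the Fourier series of $u$, since $R^{-2}\sum_k(1+|k|^2)^{-2}\le C$. For the last bound, pair the equation with $e^{|x|}u$. The term involving $H$ is nonnegative. The term in which the derivative falls on the weight is at most $\frac12\int e^{|x|}(|u|^2+|\nabla u|^2)$ in absolute value. Therefore
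\[
\tfrac12\int_\T e^{|x|}\big(|u|^2+|\nabla u|^2\big)\le\int_\T e^{|x|}|b|\,|u| ,
\]
and Cauchy--Schwarz completes the proof.
\end{proof}

The next bounds are Stein factors of the kind studied by Mackey and Gorham \cite{MG16}.

\begin{lemma}\label{lem:poisson}
Let $g$ be as in \eqref{eq:kappa}, let $s\in[0,1]$, and let $f(y)=|y|^2/2+sg(y)$. There is $u\in C^2(\R^n)$ such that
\[
\nabla f\cdot\nabla u-\Delta u=g-\pi_s(g),\qquad |\nabla u|\le G,\qquad \|\nabla^2u\|\le(1+G)\kappa .
\]
\end{lemma}

\begin{proof}
Let $Z_t^y$ solve $dZ_t=-\nabla f(Z_t)\,dt+\sqrt2\,dW_t$ with $Z_0=y$. Its invariant law is $\pi_s$. Since $\nabla^2f\succeq I$, the first variation satisfies $\|\nabla_yZ_t^y\|\le e^{-t}$. The second variation then satisfies
\[
\|\nabla_y^2Z_t^y\|\le\int_0^te^{-(t-r)}\kappa e^{-2r}\,dr\le\kappa e^{-t}.
\]
Consequently $u(y)=\int_0^\infty(\E[g(Z_t^y)]-\pi_s(g))\,dt$ is well defined and may be differentiated twice under the integral, with the stated bounds. The equation follows by integrating the backward Kolmogorov equation in time.
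\end{proof}

\begin{lemma}\label{lem:extrap}
Let $\Psi\in C^k([0,k^2h])$, and for $1\le j\le k$ put
\[
c_j=\frac{2(-1)^{j-1}(k!)^2}{(k-j)!\,(k+j)!}.
\]
Then $|c_j|\le2$ and
\[
\Big|\Psi(0)-\sum_{j=1}^kc_j\Psi(j^2h)\Big|\le k!\,h^k\sup|\Psi^{(k)}| .
\]
\end{lemma}

\begin{proof}
The numbers $c_j=\prod_{i\ne j}i^2/(i^2-j^2)$ are the Lagrange weights at $0$ for the nodes $j^2h$. The interpolation error is at most $\sup|\Psi^{(k)}|\prod_j(j^2h)/k!$. The bound on $c_j$ follows from $(k-j)!\,(k+j)!\ge(k!)^2$.
\end{proof}

\end{document}
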